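\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\wdt}[1]{\widetilde{#1}}
\newcommand{\pl}{\partial}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\otr}{\operatorname{Tr}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sB}{\mathcal B}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theostar}{Theorem}
\renewcommand{\thetheostar}{\Alph{theostar}}

\numberwithin{equation}{section}

\title{The Bergeron--Venkatesh upper bound for hyperbolic three--manifolds and orbifolds}
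\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torsion in the abelianisation of a congruence lattice of covolume $v$ in $\PSL_2(\CC)$ has order at most $\exp(v/6\pi+o(v))$. This is the upper half of the Bergeron--Venkatesh conjecture for trivial coefficients, without any assumption that the lattices be commensurable, uniform or torsion-free.

For arbitrary finite-volume manifolds converging to $\HH^3$ in the Benjamini--Schramm sense we prove the same bound with an additional term coming from short geodesics, whose coefficient is optimal.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Torsion in the homology of congruence lattices}

For a group or a space $Y$ we write $t(Y)$ for the order of the torsion subgroup of $H_1(Y;\ZZ)$. N. Bergeron and A. Venkatesh \cite{BV} conjectured that
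\begin{equation}\label{conj}
\lim_{n\to\infty}\frac{\log t(\Gamma_n)}{\vol(\Gamma_n\bs\HH^3)}=\frac1{6\pi}
\end{equation}
for any tower $\Gamma_n$ of congruence subgroups with trivial intersection in an arithmetic lattice of $\PSL_2(\CC)$. The same limit is expected when the commensurability class varies \cite{Be}, for example for the Bianchi groups as the discriminant grows.

The natural setting for this question is Benjamini--Schramm convergence \cite{7S}. For a lattice $\Gamma$ with quotient $O=\Gamma\bs\HH^3$ put
\[
\iota(x)=\frac12\min_{\gamma\in\Gamma-\{1\}}d(x,\gamma x),\qquad O_{\le r}=\{x\in O:\iota(x)\le r\}.
\]
A sequence $O_n$ is \emph{BS-convergent to $\HH^3$} if $\vol (O_n)_{\le r}=o(\vol O_n)$ for all $r>0$.

For uniform lattices the analogue of \eqref{conj} is proved in \cite{BV,7S} for strongly acyclic coefficients, where the Laplacians have a uniform spectral gap. J. Raimbault \cite{R} extended the analytic part of the argument to BS-convergent manifolds with cusps, under hypotheses on the systole, the cusps and the intertwining operators. With trivial coefficients there is no gap. To our knowledge the only general result with the predicted constant is then that of T. L\^e \cite{Le}, who proved the upper bound in \eqref{conj} for BS-convergent \emph{covers of a fixed manifold}. For arithmetic manifolds in varying commensurability classes, the work of M. Fr\k{a}czyk \cite{Fr} and of Fr\k{a}czyk, S. Hurtado and Raimbault \cite{FHR} gives $\log t(M)\le C\vol M$ with an unspecified constant $C$.

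\subsection{The upper bound for arithmetic lattices}

Our first result gives the predicted constant for all congruence lattices.

\begin{theostar}\label{A}
Let $\Gamma_n$ be arithmetic lattices in $\PSL_2(\CC)$ such that $O_n=\Gamma_n\bs\HH^3$ is BS-convergent to $\HH^3$. Then
\[
\limsup_{n\to\infty}\frac{\log t(\Gamma_n)}{\vol O_n}\le\frac1{6\pi}.
\]
In particular this holds for any sequence of pairwise non-conjugate congruence lattices, and for any sequence of pairwise non-commensurable arithmetic lattices.
\end{theostar}

The last sentence follows from the first because these sequences are BS-convergent to $\HH^3$ by a theorem of Fr\k{a}czyk and Raimbault \cite{FR}. For instance, if $F$ ranges over the imaginary quadratic fields and $D_F$ is the discriminant, Humbert's volume formula gives
\[
\log t\bigl(\PSL_2(\mathcal O_F)\bigr)\le(1+o(1))\,\frac{|D_F|^{3/2}\zeta_F(2)}{24\pi^3}.
\]

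\subsection{General manifolds and short geodesics}

Theorem \ref{A} is false without arithmeticity. U. Bader, T. Gelander and R. Sauer \cite{BGS} constructed by Dehn surgery BS-convergent sequences in which $\log t(M_n)/\vol M_n$ has any prescribed limit in $[0,+\infty]$. Our second result shows that short geodesics are the only cause of excess torsion, and measures their effect. All manifolds in this paper are orientable.

\begin{theostar}\label{B}
Let $M_n$ be finite-volume hyperbolic three--manifolds which are BS-convergent to $\HH^3$, and let $0<\ell_0\le1$. Then
\begin{equation}\label{ineqB}
\log t(M_n)\le\frac{\vol M_n}{6\pi}+\frac12\sum_{\ell(\gamma)<\ell_0}\log\frac1{\ell(\gamma)}+o(\vol M_n),
\end{equation}
where the sum is over the primitive unoriented closed geodesics of $M_n$ of length less than $\ell_0$. The coefficient $1/2$ cannot be replaced by a smaller one.
\end{theostar}

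There is no hypothesis on the cusps. It follows that for every $\eps>0$ there is an $r$ such that \emph{every} closed hyperbolic three--manifold with systole at least $r$ satisfies
\[
t(M)\le\exp\bigl((1/6\pi+\eps)\vol M\bigr).
\]
Suppose that such an $M$ is a mapping torus, and that its monodromy has eigenvalues $\lambda_i$ on the first homology of the fibre. Applying the bound to the cyclic covers of $M$ and using \cite{SW} we get $\sum_i\log^+|\lambda_i|\le(1/6\pi+\eps)\vol M$, whatever the genus of the fibre.

\subsection{Regulators and small eigenvalues}

For a closed Riemannian three--manifold $M$ let $R(M)$ be the covolume of $H^1(M;\ZZ)$ in the space of harmonic forms with the $L^2$-norm. For $\delta>0$ put
\[
E_\delta(M)=\frac12\sum_{0<\lambda<\delta}\log\frac\delta\lambda,
\]
where $\lambda$ runs over the eigenvalues of the Laplacian on $1$-forms. The next result says that any deficit in \eqref{conj} is made up exactly by these two quantities.

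\begin{theostar}\label{C}
Let $M_n$ be closed hyperbolic three--manifolds which are BS-convergent to $\HH^3$ and have systole bounded away from $0$. Then $\liminf_n\log R(M_n)/\vol M_n\ge0$ and
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\left|\frac{\log t(M_n)+2\log R(M_n)+E_\delta(M_n)}{\vol M_n}-\frac1{6\pi}\right|=0.
\]
In particular $R(M_n)\le\exp\bigl((\frac1{12\pi}+o(1))\vol M_n\bigr)$, and the least positive eigenvalue on $1$-forms is at least $\exp\bigl(-(\frac1{3\pi}+o(1))\vol M_n\bigr)$.
\end{theostar}

\subsection{Outline of the proofs}

We do not use regularised analytic torsion. Instead we double the thick part of $O_n$ to obtain a closed manifold of bounded geometry, which is hyperbolic on most of its volume (Section \ref{double}). The Cheeger--M\"uller theorem applies to it, and the small eigenvalues on $1$-forms have a favourable sign (Section \ref{analytic}). The regulator could have the wrong sign. We bound it from below by counting spanning trees (Lemma \ref{trees}), and this requires no rate of decay for the normalised Betti numbers.

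It remains to put the thin part back. Torsion alone is not stable under this operation, since a single relation can turn an infinite cyclic group into a huge finite one. However, the \emph{product} of the torsion and the regulator grows at most by the length of the attaching map when a $2$-cell is attached (Lemma \ref{attach}). This is the product which the doubling controls. Cusps, singular loci and Margulis tubes are then all handled by counting cells (Section \ref{fill}).

\subsection{Remarks}

\subsubsection{The lower bound}
We do not prove the lower bound in \eqref{conj}, which remains open, nor do we show that the constant $1/6\pi$ is attained. No lower bound holds in the generality of Theorem \ref{B}, since J. Brock and N. Dunfield \cite{BD} constructed integer homology spheres which are BS-convergent to $\HH^3$. For other recent negative results see Q. Guo's cofinal towers without torsion \cite{Guo} and H. Kammeyer's counterexample to determinant approximation \cite{Ka}.

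\subsubsection{Earlier ideas used here}
The separation of small and large times is as in \cite{BV,7S,R}, and the upper semicontinuity of determinants is also the basis of \cite{Le}. The role of regulators and small eigenvalues was brought out by Bergeron, \c Seng\"un and Venkatesh \cite{BSV}. Their lower bound for the regulator loses a power of the volume for each unit of $b_1$, so they assume that $b_1=o(\vol/\log\vol)$. Lemma \ref{functions} is a continuous counterpart of the estimate behind R. Lyons's theorem on the number of spanning trees \cite{Ly}. The colouring argument in Lemma \ref{transverse} is S. Donaldson's \cite{Do}, and the estimate \eqref{thin_arith} follows an argument of \cite{FHR}.

\section{Torsion and regulators of two-dimensional complexes}

\subsection{Covolumes}

For a discrete subgroup $\Lambda$ of a Euclidean space, $\covol\Lambda$ denotes its covolume in the subspace that it spans, with $\covol\{0\}=1$. We use two standard facts.
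\begin{itemize}
\item If $F$ is a subspace spanned by elements of $\Lambda$, then $\covol\Lambda$ is the product of $\covol(\Lambda\cap F)$ and the covolume of the projection of $\Lambda$ on $F^\perp$.
\item If $F\subset\RR^m$ is a rational subspace, then $F\cap\ZZ^m$ and $F^\perp\cap\ZZ^m$ have the same covolume.
\end{itemize}

Let $\sG$ be a finite graph with edge set $E$. It may be disconnected and have loops or multiple edges. Let $B^1\subset\ZZ^E$ be the group of integral coboundaries, and give $H^1(\sG;\RR)=\RR^E/\RR B^1$ the quotient Euclidean norm. Let $\tau(\sG)$ be the number of maximal forests in $\sG$. Kirchhoff's theorem states that
\begin{equation}\label{kirchhoff}
(\covol B^1)^2=\tau(\sG).
\end{equation}

\begin{lem}\label{trees}
If $\sG$ has $V$ vertices, then every subgroup $\Lambda$ of rank $k$ in $H^1(\sG;\ZZ)$ satisfies
\[
\covol\Lambda\ge\binom{V+k}{k}^{-1/2}.
\]
\end{lem}

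\begin{proof}
Let $m\le V$ be the rank of $B^1$. The preimage $\wdt\Lambda\subset\ZZ^E$ of $\Lambda$ has rank $m+k$, and by \eqref{kirchhoff} we have $(\covol\wdt\Lambda)^2=\tau(\sG)(\covol\Lambda)^2$.

Call a set of $m+k$ edges a \emph{basis} if the corresponding coordinate functions are linearly independent on $\wdt\Lambda$. By the Cauchy--Binet formula $(\covol\wdt\Lambda)^2$ is a sum of squares of nonzero integers, one for each basis, so it is at least the number of bases. The $m$ edges of a maximal forest give independent functions on $B^1$, hence on $\wdt\Lambda$. Thus every maximal forest is contained in a basis. Each basis contains at most $\binom{m+k}{k}$ maximal forests, so there are at least $\tau(\sG)\binom{m+k}{k}^{-1}$ bases.
\end{proof}

We will always use this together with the following elementary fact: if $V_n=O(v_n)$ and $k_n=o(v_n)$, then
\begin{equation}\label{binomial}
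\log\binom{V_n+k_n}{k_n}=o(v_n).
\end{equation}

\subsection{Attaching cells}

Let $K$ be a finite $2$-complex with $1$-skeleton $K^{(1)}$. Let $R(K)$ be the covolume of the subgroup $H^1(K;\ZZ)$ of $H^1(K^{(1)};\RR)$. For a $2$-cell $\sigma$ let $|\pl\sigma|$ be the Euclidean norm of its boundary in $\ZZ^E$. This is at most the number of edges in the attaching loop.

\begin{lem}\label{attach}
Let $K'$ be a subcomplex of $K$. Then
\[
t(K)R(K)\le t(K')R(K')\prod_\sigma\max(1,|\pl\sigma|),
\]
where $\sigma$ runs over the $2$-cells of $K$ which are not in $K'$.
\end{lem}

\begin{proof}
Let $B_1(K)\subset\ZZ^E$ be the group of boundaries. It has index $t(K)$ in $\RR B_1(K)\cap\ZZ^E$. The latter has the same covolume as its orthogonal in $\ZZ^E$, which is the group of integral cocycles. By \eqref{kirchhoff} this covolume is $R(K)\sqrt{\tau(K^{(1)})}$. Hence
\[
t(K)R(K)=\frac{\covol B_1(K)}{\sqrt{\tau(K^{(1)})}},
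\]
and the same formula holds for $K'$.

Adjoining an integral vector $v$ to a subgroup of $\ZZ^E$ multiplies its covolume by at most $|v|$ if the rank increases, and by at most $1$ otherwise. This bounds the ratio of the numerators. For the denominators, each maximal forest of $K'^{(1)}$ extends to a maximal forest of $K^{(1)}$, from which it is recovered by intersecting with $K'$. Thus $\tau(K^{(1)})\ge\tau(K'^{(1)})$.
\end{proof}

\subsection{Complexes associated with nets}\label{nets}

Let a group $\Pi$ act properly by isometries on a simply connected geodesic space $\wdt Z$, with compact quotient $Z$. The action need not be free. Let $\sN$ be a finite set with a map to $Z$ whose image is $\rho$-dense. Choose a lift $\wdt x\in\wdt Z$ for each $x\in\sN$, and place the element $(x,g)$ of $\sN\times\Pi$ at the point $g\wdt x$.

Define a $2$-complex $\wdt K$ with vertex set $\sN\times\Pi$ as follows. It has an edge for each ordered pair of vertices at distance at most $3\rho$, and a triangle for each ordered triple of vertices at pairwise distances at most $3\rho$. Repeated vertices are allowed. The group $\Pi$ acts freely on $\wdt K$, and we put $K(Z,\sN)=\Pi\bs\wdt K$. The following is classical.

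\begin{lem}\label{rips}
The complex $\wdt K$ is simply connected. Hence $K(Z,\sN)$ has fundamental group $\Pi$.
\end{lem}

\begin{proof}
Points at distance at most $\rho$ have nearest vertices at distance at most $3\rho$, so $\wdt K$ is connected. Realise an edge loop by geodesic segments and contract it in $\wdt Z$. Triangulate the contracting disc so that the image of each triangle has diameter at most $\rho/4$. Send each new vertex of the disc to a nearest vertex of $\wdt K$.

This contracts in $\wdt K$ a loop in which each original edge $(a,b)$ is replaced by a chain $a=c_0,\ldots,c_m=b$. There is a $j$ such that $c_0,\ldots,c_j$ are within $3\rho/2+\rho/4+\rho<3\rho$ of $a$, and $c_j,\ldots,c_m$ are within the same distance of $b$. So the chain is homotopic to $a,c_j,b$, and hence to the edge $(a,b)$.
\end{proof}

If $Z$ is a compact Riemannian manifold, possibly with boundary, we apply this to the universal cover of each component. Suppose that all loops of length at most $9\rho$ in $Z$ are contractible. Then the cells of $K(Z,\sN)$ are simply the ordered pairs and triples in $\sN$ at pairwise distances at most $3\rho$. Sending edges to shortest paths induces an isomorphism on $H_1$.

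\section{Analytic torsion in bounded geometry}\label{analytic}

\subsection{Asymptotically hyperbolic sequences}

Fix a lower bound for the injectivity radius and upper bounds for the curvature and each of its covariant derivatives. Let $\sB$ be the class of closed oriented Riemannian three--manifolds, not necessarily connected, which satisfy these bounds. Fix $\rho\in\,]0,1/10[$ such that $10\rho$ is less than the bound for the injectivity radius. In this section constants depend only on $\sB$ and $\rho$.

A sequence $W_n\in\sB$ is \emph{asymptotically hyperbolic} if, for every $r$, the points whose $r$-ball is not isometric to a ball of $\HH^3$ form a set of volume $o(\vol W_n)$.

Let $\Delta^p$ be the Laplacian on $p$-forms and $k_p(s,x)$ the pointwise trace of its heat kernel at time $s$. On $\HH^3$ the Plancherel formula gives
\begin{equation}\label{heatH3}
k_0^\HH(s)=(4\pi s)^{-3/2}e^{-s},\qquad k_1^\HH(s)=k_0^\HH(s)+2(4\pi s)^{-3/2}(1+2s).
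\end{equation}
We use the following standard consequences of elliptic regularity and finite propagation speed (see \cite{CGT}, \cite[Section 2]{LS}). They hold uniformly for $W\in\sB$.
\begin{itemize}
\item A harmonic form satisfies $|\omega(x)|\le C\|\omega\|_{L^2(B(x,1))}$.
\item The function $k_p(s,\cdot)$ is bounded for each $s$, and its asymptotic expansion as $s\to0$ holds with uniform remainders.
\item Given $s$ and $\eps$ there is an $r$ such that $|k_p(s,x)-k_p^\HH(s)|\le\eps$ whenever the $r$-ball about $x$ is isometric to a ball of $\HH^3$.
\end{itemize}
Thus in an asymptotically hyperbolic sequence we have, for all $s>0$ and $p=0,1$,
\begin{equation}\label{convheat}
\lim_{n\to\infty}\frac{\otr e^{-s\Delta^p[W_n]}}{\vol W_n}=k_p^\HH(s).
\end{equation}
The right-hand side tends to $0$ as $s\to\infty$, so
\begin{equation}\label{betti}
b_0(W_n)+b_1(W_n)=o(\vol W_n).
\end{equation}

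\subsection{A lower bound for regulators}

Let $\sG$ be a graph whose vertices form a $\rho$-separated subset of $W\in\sB$. Suppose that its edges are paths of length at most $3\rho$, with at most one edge for each ordered pair of vertices. Then $\sG$ has $O(\vol W)$ vertices and bounded valence. By the pointwise bound above, a harmonic $1$-form satisfies
\begin{equation}\label{periods}
\sum_{e\in E}\left|\int_e\omega\right|^2\le C^2\|\omega\|^2_{L^2(W)}.
\end{equation}
So the map $H^1(W;\RR)\to H^1(\sG;\RR)$ has norm at most $C$.

\begin{lem}\label{regulator}
Let $W_n\in\sB$ be asymptotically hyperbolic and let $\Lambda_n$ be any subgroup of $H^1(W_n;\ZZ)$. Then $\log\covol\Lambda_n\ge-o(\vol W_n)$ for the $L^2$-norm on harmonic forms.
\end{lem}

\begin{proof}
Let $\sG$ be the $1$-skeleton of $K(W_n,\sN)$ for a maximal $\rho$-separated set $\sN$. By Lemma \ref{rips} the group $\Lambda_n$ embeds in $H^1(\sG;\ZZ)$. If $k$ is its rank, then \eqref{periods} and Lemma \ref{trees} give
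\[
\covol\Lambda_n\ge C^{-k}\binom{|\sN|+k}{k}^{-1/2}.
\]
We conclude by \eqref{betti} and \eqref{binomial}.
\end{proof}

\subsection{Small eigenvalues on functions}

\begin{lem}\label{functions}
For $W\in\sB$ and $s\ge1$ we have $\otr e^{-s\Delta^0}-b_0(W)\le Cs^{-1/2}\vol W$.
\end{lem}

\begin{proof}
We may suppose that $W$ is connected. Take a maximal $\rho$-separated set $\sN$, join points at distance at most $3\rho$, and let $B_x$ be the ball of radius $4\rho$ about $x\in\sN$. The graph is connected and has bounded valence.

Let $L\ge1$ be an integer. Take a rooted spanning tree and repeatedly remove a minimal branch with at least $L$ vertices, then merge what is left with an adjacent piece. This partitions $\sN$ into at most $\max(1,|\sN|/L)$ connected sets $P$, each with at most $CL$ elements.

The balls $B_x$ satisfy a uniform Poincar\'e inequality, and adjacent balls overlap in a set of volume bounded below. Hence the means of a function $f$ on adjacent balls $B_x,B_y$ differ by at most $C(\|df\|_{L^2(B_x)}+\|df\|_{L^2(B_y)})$. Summing along paths in $P$ we see that, if $f$ has mean zero on $U_P=\bigcup_{x\in P}B_x$, then
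\[
\|f\|^2_{L^2(U_P)}\le CL^2\sum_{x\in P}\|df\|^2_{L^2(B_x)}.
\]
If this holds for all $P$, then $\|f\|^2\le CL^2\|df\|^2$ on $W$. By the min-max principle there are therefore at most $|\sN|/L$ positive eigenvalues smaller than $1/CL^2$.

So there is a $c>0$ such that the number of eigenvalues in $]0,\lambda]$ is at most $C\sqrt\lambda\vol W$ for all $\lambda\le c$. These eigenvalues contribute $O(s^{-1/2}\vol W)$ to the trace. The others contribute at most $e^{-c(s-1)}\otr e^{-\Delta^0}=O(e^{-cs}\vol W)$.
\end{proof}

\subsection{The Cheeger--M\"uller equality in the limit}

\begin{prop}\label{budget}
Let $W_n\in\sB$ be asymptotically hyperbolic. Then
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\left|\frac{\log t(W_n)+2\log R(W_n)+E_\delta(W_n)}{\vol W_n}-\frac1{6\pi}\right|=0.
\]
In particular, since $E_\delta\ge0$,
\begin{equation}\label{upperW}
\log t(W_n)+2\log R(W_n)\le\frac{\vol W_n}{6\pi}+o(\vol W_n).
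\end{equation}
\end{prop}

\begin{proof}
Write $W=W_n$. The theorem of Cheeger and M\"uller \cite{Ch,Mu}, together with Poincar\'e duality, reads
\begin{equation}\label{CM}
\log t(W)+2\log R(W)=\frac12\log{\det}'\Delta^1-\frac32\log{\det}'\Delta^0+\sum_i\log\vol W^i.
\end{equation}
Here the $W^i$ are the components of $W$, and $\det'$ is the zeta-regularised product of the positive eigenvalues. The last sum lies between $-Cb_0$ and $b_0\log(\vol W/b_0)$, so it is $o(\vol W)$ by \eqref{betti}.

Put $k=k_1-3k_0$. The terms in $s^{-3/2}$ cancel, so as $s\to0$ we have $k(s,x)=a(x)s^{-1/2}+O(s^{1/2})$ uniformly, where $a$ is a constant multiple of the scalar curvature. For $T\ge1$ put
\[
F_T(x)=\int_0^T\bigl(k(s,x)-a(x)s^{-1/2}\bigr)\frac{ds}s-2a(x)T^{-1/2},\qquad
J_p(T)=\int_T^\infty\bigl(\otr e^{-s\Delta^p}-b_p\bigr)\frac{ds}s.
\]
Splitting at $T$ the Mellin transforms which define the determinants, we get
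\[
\log{\det}'\Delta^1-3\log{\det}'\Delta^0=-\int_WF_T-J_1(T)+3J_0(T)+(b_1-3b_0)(\log T-\Gamma'(1)).
\]
For fixed $T$ the last term is $o(\vol W)$ by \eqref{betti}, and $J_0(T)=O(T^{-1/2}\vol W)$ by Lemma \ref{functions}.

By \eqref{convheat} and dominated convergence, the mean of $F_T$ on $W_n$ tends to the corresponding constant $F_T^\HH$ for $\HH^3$. By \eqref{heatH3} we have $k^\HH(s)-a^\HH s^{-1/2}=-2(4\pi s)^{-3/2}(e^{-s}-1+s)$. Therefore
\[
F_T^\HH=-2(4\pi)^{-3/2}\,\Gamma(-3/2)+O(T^{-1/2})=-\frac1{3\pi}+O(T^{-1/2}).
\]

Finally $\int_T^\infty e^{-s\lambda}ds/s=\log^+(1/T\lambda)+O(e^{-T\lambda})$ for all $\lambda>0$. Summing over the spectrum and using \eqref{convheat} we get
\[
J_1(T)=2E_{1/T}(W)+O(T^{-1/2}\vol W)+o(\vol W).
\]
Substituting all this in \eqref{CM} and letting $T=1/\delta$ tend to infinity proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
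The $M_n$ form an asymptotically hyperbolic sequence in a class $\sB$. The first two statements are thus given by Lemma \ref{regulator} and Proposition \ref{budget}. The last two follow because $\log t$ and $E_\delta$ are nonnegative, and $E_\delta\ge\frac12\log(\delta/\lambda)$ for every positive eigenvalue $\lambda$.
\end{proof}

\section{Doubling the thick part}\label{double}

In this section $O=\Gamma\bs\HH^3$ for an arbitrary lattice $\Gamma$ in $\PSL_2(\CC)$. The function $\iota$ is $1$-Lipschitz, and $\{\iota\ge r\}$ is compact and avoids the singular locus for all $r>0$.

\subsection{A uniformly regular boundary}

\begin{lem}\label{transverse}
There are absolute constants $\eta>0$ and $A_1,A_2,\ldots$ such that for every $O$ there is a smooth function $f$ on $O$ with
\[
|f-(\min(\iota,5)-3)|\le\tfrac14,\qquad|\nabla^jf|\le A_j\quad(j\ge1),\qquad|f|+|df|\ge\eta\ \text{ on }\{\iota\ge2\}.
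\]
\end{lem}

\begin{proof}
Let $f_0$ be the convolution on $\HH^3$ of $\min(\iota,5)-3$ with a fixed smooth radial probability density supported in the ball of radius $1/8$. Its derivatives are bounded by absolute constants.

Choose a maximal $1/4$-separated subset of $\{\iota\ge2\}$. For $x$ in this set let $B_x$ be the closed ball of radius $1/4$ about $x$. Let $\phi_x$ be a fixed radial function with values in $[0,1]$, equal to $1$ near $B_x$ and supported in the ball of radius $1/2$. Colour the points $x$ with an absolute number $m$ of colours so that the $\phi_x$ of any one colour have disjoint supports. All functions $f_0+\sum a_x\phi_x$ with $|a_x|\le1/8m$ satisfy the first two conditions, with absolute constants.

For each $\delta>0$ there is an $\eta(\delta)>0$ with the following property. For any such function $u$ and any $x$, there is an $a$ with $|a|\le\delta$ and $|u+a|+|du|\ge\eta(\delta)$ on $B_x$. Indeed, otherwise a sequence of counterexamples, viewed on a fixed ball of $\HH^3$, would subconverge smoothly to a function all of whose values in $[-\delta,\delta]$ are attained and critical. This contradicts Sard's theorem.

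Now choose the $a_x$ one colour at a time. For the colour $j$ apply the property to the function obtained so far, with $\delta=\delta_j\le1/8m$. Take $\delta_j$ so small that the $C^1$-norm of the $j$th modification is at most $\eta(\delta_i)/4m$ for all $i<j$. The final function satisfies $|f|+|df|\ge\frac12\min_j\eta(\delta_j)$ on every $B_x$.
\end{proof}

Fix a smooth nondecreasing function $\chi$ on $\RR$ such that $\chi(u)=u$ for $u\le1/4$ and $\chi$ is constant for $u\ge1/2$. Put
\[
X=\{f\ge0\},\qquad W=\{(x,y)\in O\times\RR:\ y^2=\chi(f(x))\},\qquad W^+=W\cap\{y\ge0\}.
\]
We have $\{\iota\ge4\}\subset X\subset\{\iota\ge2\}$. The projection $W^+\to X$ is a $1$-Lipschitz homeomorphism, and it is a local isometry over $\{\iota>4\}$. The manifold $W$ is the double of $W^+$, and the reflection $\sigma:y\mapsto-y$ is an isometry of $W$.

The function $y^2-\chi\circ f$ has uniformly bounded derivatives near $W$. Its differential is bounded below on $W$, because where $|y|$ is small $f$ is small too and so $|df|\ge\eta/2$. By the implicit function theorem $W$ belongs to a class $\sB$ which does not depend on $O$, and the part of $W$ above any unit ball of $O$ has bounded volume.

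It follows that if $O_n$ is BS-convergent to $\HH^3$, then the corresponding $W_n$ are asymptotically hyperbolic and
\begin{equation}\label{volW}
\vol W_n=2\vol O_n+o(\vol O_n).
\end{equation}

\subsection{Torsion and regulator of the thick part}

Fix $\rho$ as in Section \ref{analytic} for this class $\sB$. By symmetry the path metric of $W^+$ is the restriction of that of $W$. Loops of length at most $10\rho$ in $W^+$ are contractible in $W^+$, since it is a retract of $W$. Let $\sN'$ be a maximal $\rho$-separated subset of $W^+$ and put $K'=K(W^+,\sN')$.

\begin{prop}\label{thick}
If $O_n$ is BS-convergent to $\HH^3$, then $b_1(K_n')=o(\vol O_n)$ and
\[
\log\bigl(t(K_n')R(K_n')\bigr)\le\frac{\vol O_n}{6\pi}+o(\vol O_n).
\]
\end{prop}

\begin{proof}
We drop the index $n$. By Lemma \ref{rips} we have $H_1(K')\cong H_1(W^+)$. The folding retraction $W\to W^+$ and Poincar\'e--Lefschetz duality give
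\[
H_1(W)\cong H_1(W^+)\oplus H_1(W^+,\pl W^+)\cong H_1(W^+)\oplus H^2(W^+).
\]
Hence $b_1(K')\le b_1(W)=o(\vol O)$ by \eqref{betti}. The torsion of $H^2(W^+)$ is isomorphic to that of $H_1(W^+)$, so
\begin{equation}\label{square}
t(W)=t(K')^2.
\end{equation}

Let $\Lambda\subset H^1(W;\ZZ)$ be the pull-back of $H^1(W^+;\ZZ)$ by the retraction. It is a direct summand, and it spans the subspace of $\sigma$-invariant classes. The orthogonal projection on the complement of this subspace is $\frac12(1-\sigma^*)$. Therefore
\[
R(W)=\covol\Lambda\cdot\covol\left(\tfrac12(1-\sigma^*)H^1(W;\ZZ)\right).
\]
Lemma \ref{regulator} applies to the subgroup $(1-\sigma^*)H^1(W;\ZZ)$, and the factor $\frac12$ changes its covolume by at most $2^{b_1(W)}$. Thus $\log\covol\Lambda\le\log R(W)+o(\vol O)$.

Integration along edges maps $\Lambda$ isomorphically onto $H^1(K';\ZZ)$. By \eqref{periods} we get $R(K')\le C^{b_1(W)}\covol\Lambda$. With \eqref{square} this gives
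\[
2\log\bigl(t(K')R(K')\bigr)\le\log t(W)+2\log R(W)+o(\vol O),
\]
and we conclude by \eqref{upperW} and \eqref{volW}.
\end{proof}

\section{Filling in the thin part}\label{fill}

\subsection{A complex for the truncated orbifold}

Fix $\mu\in\,]0,1[$ such that, in any lattice, the elements which move a given point by at most $\mu$ generate an elementary group. For each parabolic fixed point consider the horoball of points moved less than $\mu$ by a parabolic element fixing it. These horoballs are disjoint. We call \emph{deep cusps} the images in $O$ of their points at distance more than $1$ from the boundary. We work in one of the following two situations.
\begin{itemize}
\item[(a)] The lattice $\Gamma$ is arbitrary and $Z$ is the complement in $O$ of the deep cusps. The space $\wdt Z$ is the preimage of $Z$ in $\HH^3$, which is simply connected, and $\Pi=\Gamma$.
\item[(b)] The lattice $\Gamma$ is torsion-free. We fix $\ell_0<\mu$ so small that the $\mu$-Margulis tube $T_\gamma$ about any primitive closed geodesic $\gamma$ of length less than $\ell_0$ has radius $r_\gamma\ge2$. Then $Z$ is obtained from $O$ by removing the deep cusps and the open tubes of radius $r_\gamma-1$ about these geodesics. The space $\wdt Z$ is its universal cover, and $\Pi=\pi_1(Z)$.
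\end{itemize}
In both cases $Z$ is compact and contains $X$, and we use the path metrics on $Z$ and $\wdt Z$. Put
\[
N=\max_{x\in\wdt Z}\bigl|\{g\in\Pi:d(x,gx)\le10\rho\}\bigr|.
\]

We decrease $\rho$, depending only on $\mu$ and $\ell_0$, so that the following holds. In case (a), $10\rho<\mu$ and no parabolic element moves a point of $\wdt Z$ by $20\rho$ or less. In case (b), $N=1$. The latter is possible because $\iota$ is bounded below on $Z$, and the $1/2$-neighbourhood of $Z$ retracts onto $Z$. From now on constants may depend on $\mu,\ell_0,\rho$.

The removed pieces lift to convex subsets of $\HH^3$ at distance at least $2$ from each other. Hence each point of $\wdt Z$ is the centre of a hyperbolic half-ball of radius $\rho$ in $\wdt Z$. So balls in $\wdt Z$ of radius between $\rho/2$ and $4\rho$ have volume bounded above and below.

Let $\sN''$ be a maximal $\rho$-separated subset of $Z-X$. Map $\sN'$ to $Z$ by the projection $W^+\to X$. Then $\sN=\sN'\sqcup\sN''$ has $\rho$-dense image in $Z$, and we put $K=K(Z,\sN)$. By Lemma \ref{rips} its fundamental group is $\Pi$.

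\begin{lem}\label{count}
The complex $K'$ embeds in $K$, and the number of cells of $K$ which are not in $K'$ is at most $CN^3\vol O_{\le6}$.
\end{lem}

\begin{proof}
Projecting shortest paths from $W^+$ to $Z$ sends edges to edges. It sends triangles to triangles because short loops in $W^+$ are contractible. The resulting map $K'\to K$ is injective, since the cells of $K'$ are determined by their ordered vertices. The projection is a local isometry over $\{\iota>4\}$ and $\sN''\subset O_{\le4}$. So every cell of $K$ outside $K'$ has a vertex in $O_{\le5}$.

The points of $\sN'$ lie in $\{\iota\ge2\}$, and a bounded number of them lie in any unit ball. Thus at most $C\vol O_{\le6}$ of them are in $O_{\le5}$. The balls of radius $\rho/2$ in $Z$ about the points of $\sN''$ are disjoint, contained in $O_{\le6}$, and of volume at least $c/N$. Hence $|\sN''|\le CN\vol O_{\le6}$.

In $\wdt Z$, the balls of radius $\rho/2$ about the vertices in $\sN''\times\Pi$ cover each point at most $N$ times. Comparing volumes, we see that at most $CN$ vertices of $\wdt K$ are within $3\rho$ of any given vertex. So each vertex of $K$ belongs to at most $CN^2$ cells, and the bound follows.
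\end{proof}

\begin{prop}\label{general}
Let $O_n$ be BS-convergent to $\HH^3$. In situation {\rm(a)} or {\rm(b)}, suppose that
\begin{equation}\label{hypN}
N_n^3\vol(O_n)_{\le6}=o(\vol O_n).
\end{equation}
Let $K_n^+$ be obtained from $K_n$ by attaching $2$-cells along edge loops of lengths $m_{n,i}\ge1$. Then
\[
\log t(K_n^+)\le\frac{\vol O_n}{6\pi}+\sum_i\log m_{n,i}+o(\vol O_n).
\]
\end{prop}

\begin{proof}
By Lemma \ref{count} and \eqref{hypN}, the complex $K_n$ is obtained from $K_n'$ by adding $o(\vol O_n)$ vertices, edges and triangles. Lemma \ref{attach} and Proposition \ref{thick} give
\[
\log t(K_n^+)+\log R(K_n^+)\le\frac{\vol O_n}{6\pi}+\sum_i\log m_{n,i}+o(\vol O_n).
\]
The complex $K_n^+$ has $O(\vol O_n)$ vertices. Its first Betti number is at most $b_1(K_n')$ plus the number of new edges, so it is $o(\vol O_n)$. Lemma \ref{trees} and \eqref{binomial} then show that $\log R(K_n^+)\ge-o(\vol O_n)$.
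\end{proof}

\subsection{Proof of Theorem \ref{B}}

\subsubsection{The inequality}

It suffices to prove \eqref{ineqB} for small $\ell_0$, so we can use situation (b). Since $N_n=1$, condition \eqref{hypN} holds.

Let $\gamma$ be a primitive closed geodesic in $M_n$ of length $\ell<\ell_0$, and put $r=r_\gamma-1$. The tube removed about $\gamma$ has volume $\pi\ell\sinh^2r\le\vol T_\gamma$. Its meridian has length
\[
2\pi\sinh r\le2\sqrt{\pi\vol(T_\gamma)/\ell}.
\]
Choose points along the meridian with spacing at most $\rho$, and take nearest vertices. This represents it by an edge loop in $K_n$ of length $m_\gamma\le C\sqrt{\vol(T_\gamma)/\ell}$. The volume of $T_\gamma$ is bounded below, so
\[
\log m_\gamma\le\frac12\log\frac1\ell+C\vol T_\gamma.
\]
The tubes are disjoint and contained in $(M_n)_{\le1}$, hence $\sum_\gamma\vol T_\gamma=o(\vol M_n)$. Attaching a $2$-cell along each of these loops gives a complex with fundamental group $\pi_1(M_n)$. Proposition \ref{general} now yields \eqref{ineqB}.

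\subsubsection{Optimality}

We use Dehn surgery as in \cite{BGS}. Take a sequence of manifolds with cusps which is BS-convergent to $\HH^3$. Filling along sufficiently long slopes preserves this convergence (see \cite[9.2]{R}), so we may suppose that each of these manifolds $Y_n$ has exactly one cusp.

Choose a basis $\alpha,\beta$ for the homology of the cusp such that $\beta$ is torsion in $H_1(Y_n)$. Then $\alpha$ has infinite order. Let $Y_n(k)$ be the filling along $k\alpha+\beta$. The filling slope is a nonzero element divisible by $k$ in $H_1(Y_n)$ modulo torsion, so $t(Y_n(k))\ge k$.

Fix $n$ and let $k\to\infty$. The core geodesic has length $\asymp k^{-2}$ by \cite{NZ}. The other geodesics of length less than $\ell_0$ are bounded in number and have lengths bounded below. The sum in \eqref{ineqB} is thus $2\log k+O_n(1)$. Choose $k=k_n$ so large that $\log k_n$ dominates both this error term and $\vol Y_n$. Then $Y_n(k_n)$ violates \eqref{ineqB} for any coefficient smaller than $1/2$. \qed

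\subsection{Proof of Theorem \ref{A}}

We use situation (a), in which $\pi_1(K)=\Gamma$. By Proposition \ref{general} it suffices to check \eqref{hypN}. Let $\Gamma$ be arithmetic and let $d$ be the degree over $\QQ$ of its invariant trace field.

\subsubsection{Elementary subgroups}

If $\gamma\in\Gamma$ is elliptic of order $q$, the invariant trace field contains $2\cos(2\pi/q)$. So $\varphi(q)\le2d$ and $q\le8d^2$. If $\gamma$ is loxodromic, an eigenvalue of $\gamma^2$ is an algebraic integer of degree at most $2d$ whose logarithmic Mahler measure is comparable to $\ell(\gamma)$. Dobrowolski's bound then gives $\ell(\gamma)\ge c/d$ (see \cite[Chapter 12]{MR}).

An elementary subgroup $\Delta\subset\Gamma$ without parabolic elements either has order at most $60$ or preserves a geodesic. In the second case, a subgroup of index at most $2$ acts on this geodesic by translations in $\ell\ZZ$ for some $\ell\ge c/d$, with a kernel of order at most $8d^2$. In both cases we get, for all $x\in\HH^3$ and $D>0$,
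\begin{equation}\label{elementary}
\bigl|\{\gamma\in\Delta:d(x,\gamma x)\le D\}\bigr|\le Cd^3(1+D).
\end{equation}

Now let $x\in\wdt Z$, and let $\Delta$ be the elementary group generated by the elements moving $x$ by at most $10\rho$. If $\Delta$ has no parabolic elements we apply \eqref{elementary}. Otherwise $\Delta$ acts on a horosphere by Euclidean isometries, with at most $6$ different rotation parts. Two generators with the same rotation part are equal, since no parabolic element moves $x$ by $20\rho$ or less. We conclude that
\begin{equation}\label{boundN}
N\le Cd^3.
\end{equation}

\subsubsection{Fields of large degree}

The arithmetic Margulis lemma \cite[Theorem 3.1]{FHR} provides an absolute $\eps>0$ with the following property. For every arithmetic $\Gamma$ and every $x\in\HH^3$, the elements of $\Gamma$ which move $x$ by at most $\eps d$ generate a virtually nilpotent, hence elementary, group.

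Suppose that $d\ge3$, so that $\Gamma$ is uniform, and that $\eps d\ge12$. Put
\[
I(D)=\int_O\bigl|\{\gamma\in\Gamma-\{1\}:d(x,\gamma x)\le D\}\bigr|\,dx.
\]
Then $\vol O_{\le6}\le I(12)$, and $I(\eps d)\le Cd^4\vol O$ by \eqref{elementary}.

Let $\gamma$ have complex length $\ell+i\theta$, where $\ell=0$ if it is elliptic. A point $x$ at distance $r$ from its axis satisfies
\[
\cosh d(x,\gamma x)=\cosh\ell+(\cosh\ell-\cos\theta)\sinh^2r,
\]
and the volume of a tube of radius $r$ is proportional to $\sinh^2r$. Unfolding the integral we therefore get
\[
I(D)=\sum_{[\gamma]}c_\gamma\max\bigl(0,\cosh D-\cosh\ell(\gamma)\bigr),
\]
where the sum is over the nontrivial conjugacy classes and the $c_\gamma>0$ do not depend on $D$. Comparing term by term gives $I(12)\le I(\eps d)(\cosh12-1)/(\cosh\eps d-1)$. Hence
\begin{equation}\label{thin_arith}
\vol O_{\le6}\le Cd^4e^{-\eps d}\vol O.
\end{equation}

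\subsubsection{Conclusion}

Let $d_n$ be the degree for $\Gamma_n$, and fix a large $d_0$. Along the indices with $d_n\le d_0$ the numbers $N_n$ are bounded by \eqref{boundN}, so \eqref{hypN} follows from BS-convergence. Along the others, \eqref{boundN} and \eqref{thin_arith} give
\[
\frac{N_n^3\vol(O_n)_{\le6}}{\vol O_n}\le C\sup_{d>d_0}d^{13}e^{-\eps d}.
\]
The right-hand side tends to $0$ as $d_0\to\infty$. This proves \eqref{hypN}, and with it Theorem \ref{A}. \qed

\end{document}
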